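\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\drm}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

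\title{Mott's formula for Anderson models on $\ZZ^d$\\ via fractional moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mott predicted that the conductivity of localized electrons in $d$ dimensions
behaves like $\nu^2(\log 1/\nu)^{d+1}$ at low frequency $\nu$. The known
rigorous result is an upper bound with the exponent $d+2$. We derive Mott's law
from exponential decay of fractional moments of Green's function. We prove a
lower bound of the predicted order at all small frequencies, and we prove the
asymptotic formula together with its constant. The latter holds in logarithmic
mean in every dimension, and as a genuine limit on $\ZZ$ at any disorder.
\end{abstract}

\section{Introduction}

Localization for random Schr\"odinger operators can be expressed through
spectra, through eigenfunctions, or through Green's function. In an experiment
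it is seen through the conductivity. The two standard methods of the subject,
the multiscale analysis \cite{FS} and the fractional moment method \cite{AM},
both show that the dc conductivity vanishes at zero temperature, see
\cite{FS,AG}. They leave open how fast the ac conductivity tends to zero with
the frequency $\nu$. The answer expected in physics is due to Mott \cite{Mott}.
He argued that a slow field is absorbed by pairs of nearly degenerate localized
states which tunnel into each other at a rate comparable to $\nu$. Such states
lie at a distance of order $\log(1/\nu)$, and counting them gives a conductivity
of order $\nu^2(\log 1/\nu)^{d+1}$.

In this paper we prove Mott's formula at energies where fractional moments of
Green's function decay exponentially. Our first result identifies the
asymptotics, including the constant, after averaging over $\log(1/\nu)$. The
constant is determined by the density of states and by a norm which describes
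the decay of Green's function in each direction. The second result is a lower
bound of Mott's order which needs no such averaging. The third concerns the
Anderson model on $\ZZ$, where we obtain the full asymptotic formula at every
disorder strength and every energy inside the spectrum.

We now compare this with earlier work. Klein, Lenoble and M\"uller \cite{KLM}
gave a rigorous definition of the ac conductivity and, using Minami's estimate
\cite{Minami}, bounded it from above by $C\nu^2(\log 1/\nu)^{d+2}$. See
\cite{KM,CGH} for further properties of the underlying measures. To our
knowledge the exponent $d+2$ has not been improved, and no lower bound at low
frequency has been proved, even for $d=1$. In the physics literature Berezinskii
\cite{Ber} derived the one-dimensional law at weak disorder by summing diagrams,
Kirsch, Lenoble and Pastur \cite{KLP} obtained Mott's formula from a formal
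expansion in the density of potential wells, and \cite{ISOF} refines Mott's
argument by allowing the tunnelling amplitude to fluctuate. Tunnelling between
two distant sites is used rigorously, for other purposes, in \cite{AW} on trees
and in \cite{DEF} on the line.

Our starting point is the paper of Elgart, Tautenhahn and Veseli\'c \cite{ETV}
on alloy-type models with sign-changing single-site potentials. There,
fractional moment bounds are obtained by regarding matrix elements of the
resolvent as rational functions of a few coupling constants and averaging
negative powers of polynomials. This point of view was carried to higher
dimensions in \cite{ESS}. We apply it to numerators as well as denominators. In
this way it yields \emph{lower} bounds on Green's function, which is what a
proof of Mott's formula requires. Our potential may contain a sign-changing
alloy-type part, but we need an independent on-site part as well.

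The proof has three steps. First, we keep the determinant in Minami's estimate
as a weight, rather than only bounding it. This turns Mott's picture into an
estimate from both sides in terms of a tunnelling amplitude $t_y$ between the
sites $0$ and $y$. Second, we show that $-\log t_y$ grows like a norm of $y$.
This is an almost subadditive argument in the style of \cite{Der}; for energies
below the spectrum such a norm was constructed by Zerner \cite{Zer}. Third, we
show that $t_y$ cannot jump over a prescribed value $\nu$ on the way to
infinity. This follows from an isoperimetric inequality for rational functions.
In one dimension renewal theory gives more.

\section{Model and results}\label{sec:model}

We consider the random operator
\[
 H=-\Delta+V,\qquad (\Delta\psi)(x)=\sum_{y\sim x}\psi(y),\qquad
 V(x)=\omega_x+U(x)
\]
on $\ell^2(\ZZ^d)$, $d\ge1$, where $y\sim x$ means that $x$ and $y$ are nearest
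neighbours. The $\omega_x$ are i.i.d.\ with a density $\rho$ which vanishes
outside an interval $[-a,a]$ and is Lipschitz continuous and strictly positive
on $[-a,a]$. The uniform distribution is an example. The alloy-type part is
\[
 U(x)=\sum_k\tilde\omega_k\,u(x-k),
\]
where $u\colon\ZZ^d\to\RR$ has finite support and arbitrary signs, and the
$\tilde\omega_k$ are bounded, i.i.d.\ and independent of $\omega$. For $u=0$
this is the usual Anderson model. We write $\|U\|$ for the essential supremum of
$|U(0)|$, and $|x|$ for the maximum norm. For $B\subset\ZZ^d$ the symbols
$\EE_B$ and $\PP_B$ refer to the average over $\omega_x$, $x\in B$, with all
other random variables fixed. The restriction of $H$ to $\ell^2(\Gamma)$ is
denoted by $H_\Gamma$, and
$G_\Gamma(z;x,y)=\langle\delta_x,(H_\Gamma-z)^{-1}\delta_y\rangle$.

Throughout, $E$ is a fixed Fermi energy at which the following bound holds.
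\begin{itemize}
\item[\textbf{(FM)}] There are an open interval $I\ni E$, $s\in(0,1)$ and
$C,\mu>0$ such that
\[
 \EE\,|G_\Gamma(z;x,y)|^s\le C\e^{-\mu|x-y|}
\]
for all finite $\Gamma\subset\ZZ^d$, all $x,y\in\Gamma$ and all $z$ with
$\re z\in I$.
\end{itemize}
This is true at all energies if $\|\rho\|_\infty$ is small \cite{AM}. For $u=0$
it is true near the spectral edges \cite{ASFH}, and for $u=0$, $d=1$ it is true
at all energies and any disorder \cite[Appendix]{Minami}. Under (FM) the
boundary value $G(x,y)$ of Green's function at $E$ exists almost surely, and the
density of states has a continuous version $n(\cdot)$ on $I$. Moreover there is
a norm $\gamma$ on $\RR^d$ such that
\begin{equation}\label{eq:gamma}
 \EE\,\bigl|\log|G(0,x)|+\gamma(x)\bigr|=o(|x|)\qquad(|x|\to\infty).
\end{equation}
These facts are proved in Sections \ref{sec:avg} and \ref{sec:decay}.

For a cube $\Lambda$ let $\psi_j$ be a real orthonormal eigenbasis of
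$H_\Lambda$ with eigenvalues $\lambda_j$. Let $X$ be multiplication by $x_1$ and
$X_{jk}=\langle\psi_j,X\psi_k\rangle$. The current--current correlation measure
on $\RR^2$ is the weak limit
\[
 M=\lim_{\Lambda\uparrow\ZZ^d}\frac1{|\Lambda|}\,\EE\sum_{j,k}
 (\lambda_j-\lambda_k)^2X_{jk}^2\,\delta_{(\lambda_j,\lambda_k)} .
\]
The limit exists because $H$ and $[H,X]$ are bounded and local, so that all
moments converge. The zero-temperature in-phase conductivity, averaged over the
frequencies in $(0,\nu]$, is
\begin{equation}\label{eq:sigma}
 \bar\sigma(\nu)=\frac\pi\nu\int_{T_\nu}
 \frac{M(\drm\lambda,\drm\lambda')}{\lambda-\lambda'},\qquad
 T_\nu=\{(\lambda,\lambda'):\lambda'\le E<\lambda\le\lambda'+\nu\}.
\end{equation}
This is the quantity estimated in \cite{KLM}, see also \cite{KM}. We set
\begin{equation}\label{eq:kappa}
 \kappa=\frac{\pi(d+2)}{12}\,n(E)^2\int_{\{\gamma(x)\le1\}}x_1^2\,\drm x .
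\end{equation}
Our results are the following three theorems.

\begin{theorem}\label{thm:mean}
Assume \textup{(FM)}. Then
\[
 \lim_{N\to\infty}\frac1N\int_{\e^{-N}}^{\e^{-1}}
 \frac{\bar\sigma(\nu)}{\nu^2(\log1/\nu)^{d+1}}\,\frac{\drm\nu}\nu=\kappa .
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
Assume \textup{(FM)}, $\|U\|<a$ and $|E|<2d+a-\|U\|$. Then $\kappa>0$, and there
is $c>0$ such that for all sufficiently small $\nu>0$
\[
 \bar\sigma(\nu)\ge c\,\nu^2(\log1/\nu)^{d+1}.
\]
\end{theorem}

\begin{theorem}\label{thm:1d}
Let $d=1$, $u=0$ and $|E|<2+a$, and let $\gamma_E$ be the Lyapunov exponent at
$E$. Then
\[
 \lim_{\nu\downarrow0}\frac{\bar\sigma(\nu)}{\nu^2(\log1/\nu)^2}
 =\frac{\pi}{6}\,\frac{n(E)^2}{\gamma_E^3}>0 .
\]
\end{theorem}

For $u=0$ the condition on $E$ in the last two theorems says that $E$ is an
interior point of the almost sure spectrum. Theorem \ref{thm:mean} is proved in
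Section \ref{sec:two}, Theorem \ref{thm:lower} in Section \ref{sec:lower}, and
Theorem \ref{thm:1d} in Section \ref{sec:1d}.

\begin{remark}
\begin{enumerate}[(i)]
\item Under the assumptions of Theorem \ref{thm:lower}, the ratio
$\bar\sigma(\nu)/(\nu^2(\log1/\nu)^{d+1})$ lies between $c$ and $K$, except for
a set of values of $\log(1/\nu)$ of upper density at most $\kappa/K$. In
particular its lower limit is positive and finite, which determines both
exponents in Mott's formula.
\item If $\gamma$ were the Euclidean norm divided by a localization length
$\xi$, then $\kappa$ would equal $\pi|S^{d-1}|n(E)^2\xi^{d+2}/(12d)$. This is
the dependence on $n(E)$ and $\xi$ predicted by Mott. A factor $1/3$ in $\kappa$
comes from the average over $(0,\nu]$ in \eqref{eq:sigma}.
\item For $d\ge2$ we do not prove an upper bound with the exponent $d+1$ at
\emph{every} small frequency. By Proposition \ref{prop:two} this amounts to
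bounding the size of each individual level set of $y\mapsto\log t_y$. The same
difficulty arises for the boundary of the ball in first-passage percolation,
where the sharp bound of \cite{DHL} holds for most times.
\end{enumerate}
\end{remark}

Below, $c$ and $C$ denote positive constants which may depend on the model, on
$E$, and on the cardinality of a set $B$ over which we average. They never
depend on $\nu$, on the positions of sites, or on $\Gamma$. A random variable
$Y$ is called \emph{tame} if $\EE\,\e^{c|Y|}\le C$, and \emph{$B$-tame} if
$\EE_B\,\e^{c|Y|}\le C$ almost surely. A sum of boundedly many tame variables is
tame, and likewise for $B$-tame ones.

\section{Averaging lemmas for Green's function}\label{sec:avg}

A map $P$ from $\RR^B$ to a Hilbert space is \emph{multi-affine} if it is affine
in each variable. We put $\|P\|_*=(\EE_B\|P\|^2)^{1/2}$. The following lemma is
a variant of the averaging lemma for determinants in \cite{ETV}.

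\begin{lemma}\label{lem:poly}
Let $B$ be finite and $P\ne0$ multi-affine. Then
$\EE_B\|P\|^{-1/2}\le C\|P\|_*^{-1/2}$. In particular $\log\|P\|-\log\|P\|_*$ is
$B$-tame. For one variable which is uniformly distributed on an arbitrary
interval, the constants are universal.
\end{lemma}

\begin{proof}
In one variable $\|P(v)\|$ is either constant or equal to $\alpha|v-z|$ with
$\alpha>0$, $z\in\CC$. In the second case $\|P\|_*\le\alpha(a+|z|)$ and
$\int|v-z|^{-1/2}\rho(v)\,\drm v\le C(1+|z|)^{-1/2}$, which gives the claim. The
general case follows by induction, since $(\EE_{\{x\}}\|P\|^2)^{1/2}$ is the
norm of a multi-affine function of the other variables with values in an $L^2$
space. The last assertion follows by rescaling.
\end{proof}

We write $G_\Gamma=(H_\Gamma-E)^{-1}$. For finite $\Gamma$ this exists almost
surely. If $x\in\Gamma_1\subset\Gamma_2$, the resolvent identity expresses
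$(G_{\Gamma_2}-G_{\Gamma_1})\delta_x$ as the sum of
$G_{\Gamma_1}(v,x)\,G_{\Gamma_2}\delta_{v'}$ over $v\in\Gamma_1$,
$v'\in\Gamma_2\setminus\Gamma_1$ with $v\sim v'$. Hence (FM) and the
Cauchy--Schwarz inequality give
\begin{equation}\label{eq:local}
 \EE\,\|(G_{\Gamma_2}-G_{\Gamma_1})\delta_x\|^{s/2}
 \le C\e^{-c\dist(x,\Gamma_2\setminus\Gamma_1)} .
\end{equation}
For infinite $\Gamma$ we can therefore define $G_\Gamma\delta_x$ as the almost
sure limit in $\ell^2$ of $G_{\Gamma\cap[-L,L]^d}\delta_x$. Both (FM) at $z=E$
and \eqref{eq:local} extend to infinite sets. We put $G=G_{\ZZ^d}$.

Next we recall the Schur complement formula. Let $B\subset\Gamma$ be finite. For
$x\in B$ let $b_x$ be the indicator function of the neighbours of $x$ in
$\Gamma\setminus B$, and set
\[
 g_x=\delta_x+G_{\Gamma\setminus B}\,b_x,\qquad
 F(x,x')=(H-E)(x,x')-\langle b_x,G_{\Gamma\setminus B}\,b_{x'}\rangle
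 \quad(x,x'\in B).
\]
We write $F=\diag(\omega_B)-\Sigma$. The real symmetric matrix $\Sigma$ and the
vectors $g_x$ do not depend on $\omega_B$, and
\begin{equation}\label{eq:schur}
 (H_\Gamma-E)g_x=\sum_{x'\in B}F(x',x)\,\delta_{x'},\qquad
 G_\Gamma\delta_x=\sum_{x'\in B}F^{-1}(x',x)\,g_{x'} .
\end{equation}
By Cramer's rule $(\det F)\,G_\Gamma\delta_z$ is multi-affine in $\omega_B$ for
every $z\in\Gamma$. These statements pass from finite to infinite $\Gamma$
because $\det F\neq0$ almost surely. By (FM), the entries of $\Sigma$ and the
norms $\|g_x\|\ge1$ have bounded moments of order $s$. If $B=\{x\}$ we denote
the number $\Sigma$ by $\Sigma_x$, so that
$G_\Gamma(x,x)=(\omega_x-\Sigma_x)^{-1}$.

\begin{lemma}\label{lem:rational}
Let $R\ne0$ be a function of $\omega_B$ such that $R\det F$ is multi-affine.
Then $\log\|R\|-\EE_B\log\|R\|$ is $B$-tame, and
\[
 \EE_B\log\|R\|\ge\log\|R^\circ\|-C,
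\]
where $\circ$ denotes evaluation at $\omega_x=-4d\,\ii$ for all $x\in B$.
\end{lemma}

\begin{proof}
Let $Q=\det F$ and $P=RQ$. By Lemma \ref{lem:poly},
$\log\|R\|-\log(\|P\|_*/\|Q\|_*)$ is $B$-tame. We have
$\|P^\circ\|\le C\|P\|_*$. Since $\|(F^\circ)^{-1}\|\le1/(4d)$, we also have
$|Q/Q^\circ|=|\det(1+(F^\circ)^{-1}(F-F^\circ))|\le C$ for
$\omega_B\in[-a,a]^B$. Thus $\|P\|_*/\|Q\|_*\ge c\|R^\circ\|$.
\end{proof}

\begin{lemma}\label{lem:green}
\begin{enumerate}[(i)]
\item Let $x\sim x'$, and let $B\subset\Gamma$ contain $x$, $x'$ and all their
neighbours. Then $\EE_B\log|G_\Gamma(x,x')|\ge-C$.
\item If $x\in\Gamma$ has a neighbour in $\Gamma$, then
$\PP(|\Sigma_x-v|\le\eta)\le C\eta^c$ for all $v\in\RR$ and $\eta>0$.
\item Let $x\neq z$ be sites in $\Gamma$ and let $O$ be a deterministic bounded
operator from $\ell^2(\Gamma)$ to a Hilbert space. Then there is an
$\{x\}$-tame variable $Y$ such that
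\[
 \log\|OG_\Gamma\delta_z\|\ge\log\|OG_\Gamma\delta_x\|+\log|G_\Gamma(x,z)|-Y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may take $B$ minimal. Let $b,b'$ be the indicator functions of the
neighbours of $x,x'$. The rows of $F$ at $x$ and $x'$ coincide with those of
$H-E$. Using them on both sides of $F^{-1}$ we get
\[
 F(x,x)\,F(x',x')\,F^{-1}(x,x')=1+\langle b,F^{-1}b'\rangle .
\]
At the point $\circ$ the last term has modulus at most $1/2$, and the two
diagonal entries are bounded. Now apply Lemma \ref{lem:rational} to
$R=F^{-1}(x,x')$.

(ii) Apply Lemma \ref{lem:rational} in $\Gamma\setminus\{x\}$, with $B$ the set
of neighbours of $x$ in $\Gamma$, to
$R=\Sigma_x-v=E-U(x)-v+\langle\one_B,F^{-1}\one_B\rangle$. We have
$\im R^\circ=4d\,\|(F^\circ)^{-1}\one_B\|^2\ge4d\,\|F^\circ\|^{-2}$, and
$\|F^\circ\|$ has a bounded moment of order $s$. So $-\log|R|$ is bounded above
by a tame variable.

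(iii) Take $B=\{x\}$ and write $g=g_x$. Then
$G_\Gamma\delta_x=g/(\omega_x-\Sigma_x)$ and
\[
 G_\Gamma\delta_z=G_{\Gamma\setminus\{x\}}\delta_z
 +\frac{g(z)\,g}{\omega_x-\Sigma_x}.
\]
We may assume $g(z)Og\ne0$. The function
$P=(\omega_x-\Sigma_x)\,OG_\Gamma\delta_z$ is affine in $\omega_x$ and takes the
value $g(z)Og$ at $\omega_x=\Sigma_x$. Therefore
$\|P\|_*\ge c\,\|g(z)Og\|/(1+|\Sigma_x|)$. By Lemma \ref{lem:poly},
$\log|\omega_x-\Sigma_x|-\log(1+|\Sigma_x|)$ is $\{x\}$-tame. Thus, up to
$\{x\}$-tame terms, $\log\|OG_\Gamma\delta_z\|$ is at least
$\log\|g(z)Og\|-2\log|\omega_x-\Sigma_x|$. This is the assertion.
\end{proof}

Parts (i) and (iii) combine to a Harnack inequality in the mean. If $x\sim x'$
and $B$ is as in (i), then
\begin{equation}\label{eq:harnack}
 \bigl|\EE_B\log\|OG_\Gamma\delta_x\|-\EE_B\log\|OG_\Gamma\delta_{x'}\|\bigr|
 \le C,
\end{equation}
provided the two vectors do not vanish identically.

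\section{Decay rate of Green's function}\label{sec:decay}

\begin{proposition}\label{prop:norm}
There is a norm $\gamma$ on $\RR^d$ for which \eqref{eq:gamma} holds.
\end{proposition}

\begin{proof}
Put $\cL(x,y)=-\log|G(x,y)|$. The negative part of $\cL(x,y)$ is tame by (FM),
and $\cL(x,x)=\log|\omega_x-\Sigma_x|$ is tame. Lemma \ref{lem:green} gives
$\EE|\cL(x,y)|\le C$ for $x\sim y$, and
\begin{equation}\label{eq:sub}
 \cL(x,z)\le\cL(x,y)+\cL(y,z)+Y_{xyz}
\end{equation}
with $Y_{xyz}$ tame. Following a lattice path we obtain
\begin{equation}\label{eq:lip}
 \EE\,|\cL(0,x)-\cL(0,y)|\le C|x-y| .
\end{equation}
The function $x\mapsto\EE\cL(0,x)+C$ is even and subadditive. Hence
$\gamma(x)=\lim_N\EE\cL(0,Nx)/N$ exists for $x\in\ZZ^d$ and extends to a
seminorm on $\RR^d$. By (FM) and Jensen's inequality $\gamma(x)\ge\mu|x|/s$, so
$\gamma$ is a norm.

Fix $x\neq0$ and $k\ge1$. By \eqref{eq:sub}, $\cL(0,Nkx)$ is at most the sum of
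$N$ translates of $\cL(0,kx)$ and of $N$ tame terms. The shifts are mixing, so
the mean ergodic theorem and \eqref{eq:lip} give
\[
 \limsup_{N\to\infty}\EE\Bigl(\frac{\cL(0,Nx)}N-\gamma(x)\Bigr)_+
 \le\Bigl|\frac{\EE\cL(0,kx)}k-\gamma(x)\Bigr|+\frac Ck .
\]
Let $k\to\infty$. As the expectations converge to $\gamma(x)$, we conclude that
$\cL(0,Nx)/N\to\gamma(x)$ in $L^1$. For every $\epsilon>0$, finitely many
rational rays come within distance $\epsilon|y|$ of all large $y$. So
\eqref{eq:lip} implies \eqref{eq:gamma}.
\end{proof}

We now introduce the quantities which enter Mott's argument. For $y\ne0$ take
$\Gamma=\ZZ^d$ and $B=\{0,y\}$ in Section \ref{sec:avg}, and define
\begin{equation}\label{eq:t}
 t_y=\frac{|\Sigma(0,y)|}{\|g_0\|\,\|g_y\|},\qquad
 w_0=\rho(\Sigma(0,0)),\qquad w_y=\rho(\Sigma(y,y)).
\end{equation}
Note that $g_0$ and $w_0$ depend on $y$ too. If $\omega_0$ and $\omega_y$ are
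close to $\Sigma(0,0)$ and $\Sigma(y,y)$, then $g_0$ and $g_y$ are approximate
eigenfunctions at energy $E$, and $t_y$ is the tunnelling amplitude between
them.

\begin{lemma}\label{lem:t}
The density of states has a continuous version on $I$, whose value at $E$ is
$n(E)=\EE\,\rho(\Sigma_0)$, with $\Sigma_0$ taken in $\Gamma=\ZZ^d$. As
$|y|\to\infty$ we have $\EE\,w_0w_y\to n(E)^2$, and
$(\log t_y+\gamma(y))/|y|\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\Sigma_0(z)$ be defined like $\Sigma_0$, with $z$ in place of $E$. For
$\im z>0$ the number $\pi^{-1}\EE_{\{0\}}\im\langle\delta_0,(H-z)^{-1}\delta_0\rangle$
is the Poisson integral of $\rho$ at $\Sigma_0(z)$. The resolvent identity and
(FM) give $\EE|\Sigma_0(z)-\Sigma_0|^{s/2}\le C|z-E|^{s/2}$. The density $\rho$
is continuous except at $\pm a$, and $\Sigma_0$ has no atoms by
Lemma \ref{lem:green}(ii). So the averaged Poisson integral tends to
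$\EE\rho(\Sigma_0)$ as $z\to E$. The same holds at each point of $I$, which
proves the first claim.

By \eqref{eq:local}, $\Sigma(0,0)-\Sigma_0$ and $\Sigma(y,y)-\Sigma_y$ tend to
zero in probability. Mixing now gives $\EE w_0w_y\to n(E)^2$. Finally,
\eqref{eq:schur} implies
\[
 \Sigma(0,y)=\frac{G(0,y)}{G(0,0)G(y,y)-G(0,y)^2}.
\]
The logarithms of $|G(0,0)|$, $|G(y,y)|$, $\|g_0\|$ and $\|g_y\|$ are tame, and
$G(0,y)\to0$ in probability. So the last claim follows from \eqref{eq:gamma}.
\end{proof}

\section{Reduction to two sites}\label{sec:two}

From now on $\ell=\log(1/\nu)$. We define
\[
 \Phi(\tau)=\tau^2\sqrt{(1-4\tau^2)_+}\,,\qquad
 p_y(\nu)=\EE\bigl\{w_0w_y\,\Phi(t_y/\nu)\bigr\}.
\]
The function $\Phi$ is H\"older continuous, and
$\int_0^\infty\Phi(\tau)\,\drm\tau/\tau=1/12$. Since $\Phi(\tau)\le|\tau|^s$
and $t_y\le|\Sigma(0,y)|$, (FM) gives
\begin{equation}\label{eq:pbound}
 p_y(\nu)\le C\min\{1,\nu^{-s}\e^{-\mu|y|}\}.
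\end{equation}
All three theorems rest on the following statement.

\begin{proposition}\label{prop:two}
For all sufficiently small $\nu$,
\[
 \sum_{y\ne0}\bigl(|y_1|-\sqrt\ell\bigr)_+^2\,p_y(\nu)-C\ell^{d/2+1}
 \le\frac{\bar\sigma(\nu)}{\pi\nu^2}\le
 \sum_{y\ne0}\bigl(|y_1|+\sqrt\ell\bigr)^2p_y(\nu)+C\ell^{d/2+1}.
\]
\end{proposition}

We first collect some tools. Minami's lemma \cite{Minami} states that for finite
$\Lambda$, distinct $x,y\in\Lambda$, $\im z>0$, and any values of the potential
at the other sites,
\[
 \EE_{\{x,y\}}\det\bigl[\im G_\Lambda(z;v,v')\bigr]_{v,v'\in\{x,y\}}
 \le\pi^2\|\rho\|_\infty^2 .
\]
Put $W_{jk}(x,y)=(\psi_j(x)\psi_k(y)-\psi_j(y)\psi_k(x))^2$, so that
$\sum_{x,y}W_{jk}(x,y)=2$ for $j\neq k$. The spectral projection of $H_\Lambda$
for $J=[E-2\nu,E+2\nu]$ is at most $4\nu\im(H_\Lambda-E-2\ii\nu)^{-1}$.
Monotonicity of the determinant and the Cauchy--Binet formula therefore give
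\begin{equation}\label{eq:minami}
 \EE_{\{x,y\}}\sum_{\lambda_j,\lambda_k\in J}W_{jk}(x,y)\le C\nu^2,\qquad
 \EE\,\#\{j\ne k:\lambda_j,\lambda_k\in J\}\le C\nu^2|\Lambda|^2 .
\end{equation}

For functions $f\ge0$ which vanish on the diagonal let
\[
 \Psi(f)=\int\frac{f(\lambda,\lambda')}{(\lambda-\lambda')^2}\,\drm M,\qquad
 \Psi_\Lambda(f)=\frac1{|\Lambda|}\,\EE\sum_{j,k}f(\lambda_j,\lambda_k)X_{jk}^2 .
\]
Then $\bar\sigma(\nu)=\pi\Psi(f_\nu)$ with
$f_\nu=\nu^{-1}(\lambda-\lambda')\one_{T_\nu}$. We use the parameters
\[
 \eta=\exp(-\ell^{1/3}),\qquad R=\lceil\ell^2\rceil,\qquad L=R^{3d+3}.
\]
Positive powers of $\eta$ are much larger than $\nu$ and much smaller than any
negative power of $L$. We call a smooth function $f\colon\RR^2\to[0,2]$
\emph{admissible} if it has the following properties:
\begin{itemize}
\item it is supported in $J\times J\cap\{\lambda-\lambda'\ge\eta\nu/2\}$;
\item its derivatives of order $k$ are bounded by $C_k(\eta\nu)^{-k}$;
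\item it equals $f_\nu$ at distance more than $3\eta\nu$ from the boundary of
$T_\nu$.
\end{itemize}
There are admissible $f^\pm$ with
$f^-\le f_\nu\one_{\{\lambda-\lambda'>\eta\nu\}}\le f^+$. The next lemma is
proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:volume}
If $f$ is admissible and $\Lambda$ is a cube of side $L$, then
$|\Psi(f)-\Psi_\Lambda(f)|\le C\nu^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Let $f$ and $\Lambda$ be as in Lemma \ref{lem:volume}. We insert the weights
$W_{jk}$ and write
\begin{equation}\label{eq:Z}
 \Psi_\Lambda(f)=\frac1{2|\Lambda|}\sum_{x\ne y}\EE\,Z_{xy},\qquad
 Z_{xy}=\sum_{j,k}f(\lambda_j,\lambda_k)\,W_{jk}(x,y)\,X_{jk}^2 .
\end{equation}
For a fixed pair $x,y$ we use the notation of Section \ref{sec:avg} with
$\Gamma=\Lambda$ and $B=\{x,y\}$, and put $G'=G_{\Lambda\setminus B}$. We call
the pair \emph{close} if $|x-y|\le\sqrt\ell$, and \emph{distant} otherwise.

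\emph{Step 1: a good event.} Let $\cA$ be the event that
\begin{enumerate}[(a)]
\item $\|G'\|\le1/\eta$;
\item $|g_x(z)|\le\eta^6$ for $|z-x|\ge\sqrt\ell/4$, and likewise for $g_y$;
\item if the pair is distant, $\Sigma(x,x)$ and $\Sigma(y,y)$ have distance at
least $\eta$ from $\pm a$.
\end{enumerate}
This event does not depend on $\omega_x,\omega_y$. By (FM) and
Lemma \ref{lem:green}(ii), $\PP(\cA^c)\le\eta^c$. Since $|X_{jk}|\le L$ for
$j\ne k$, \eqref{eq:minami} gives $\EE\{Z_{xy}\one_{\cA^c}\}\le C\nu^2L^2\eta^c$.
These terms contribute $o(\nu^2)$ to \eqref{eq:Z}, and we work on $\cA$ from now
on. There $1\le\|g_x\|,\|g_y\|\le C/\eta$. The eigenvalue equation on
$\Lambda\setminus B$ reads
\begin{equation}\label{eq:psi}
 \psi_j=\psi_j(x)g_x+\psi_j(y)g_y+r_j,\qquad
 r_j=(\lambda_j-E)\,G'\psi_j|_{\Lambda\setminus B},
\end{equation}
so that $\|r_j\|\le|\lambda_j-E|/\eta$.

\emph{Step 2: close pairs.} If $\lambda_j\in J$, then by \eqref{eq:psi} and (b)
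the part of $\psi_j$ at distance more than $2\sqrt\ell$ from $x$ has norm at
most $\eta^5$. For $j\neq k$ and $\lambda_j,\lambda_k\in J$ this gives
$|X_{jk}|=|\langle\psi_j,(X-x_1)\psi_k\rangle|\le3\sqrt\ell$. By
\eqref{eq:minami} the close pairs contribute at most $C\nu^2\ell^{d/2+1}$ to
\eqref{eq:Z}.

\emph{Step 3: distant pairs.} Let $e_x=g_x/\|g_x\|$, $e_y=g_y/\|g_y\|$, and
define $\be\colon\RR^2\to\ell^2(\Lambda)$ by $\be\xi=\xi(1)e_x+\xi(2)e_y$. Put
$x^*=\langle e_x,Xe_x\rangle$ and $D=\langle e_y,Xe_y\rangle-x^*$. Property (b)
gives
\begin{equation}\label{eq:D}
 \be^*\be=1+O(\eta^5),\quad \be^*(X-x^*)\be=\diag(0,D)+O(L\eta^5),\quad
 |D-(y_1-x_1)|\le\sqrt\ell .
\end{equation}
By \eqref{eq:schur},
\[
 h:=\be^*(H_\Lambda-E)\be=
 \begin{pmatrix}\varepsilon_x&-\tau\\-\tau&\varepsilon_y\end{pmatrix},\qquad
 \varepsilon_v=\frac{\omega_v-\Sigma(v,v)}{\|g_v\|^2},\qquad
 \tau=\frac{\Sigma(x,y)}{\|g_x\|\|g_y\|}.
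\]
Let $h_+\ge h_-$ be the eigenvalues of $h$, and
$\Omega=h_+-h_-=((\varepsilon_x-\varepsilon_y)^2+4\tau^2)^{1/2}$. We claim that
\begin{equation}\label{eq:claim}
 \Bigl|\,\|g_x\|^2\|g_y\|^2Z_{xy}-f(E+h_+,E+h_-)\frac{D^2\tau^2}{\Omega^2}\Bigr|
 \le CL^2\eta^2\,\one_{\{\|h\|\le3\nu\}} .
\end{equation}

Let $J'=[E-\nu/\eta^2,E+\nu/\eta^2]$. By (a) and interlacing, $H_\Lambda$ has at
most two eigenvalues in $J'$. If $\|h\|\le3\nu$, then \eqref{eq:schur} gives
$\|(H_\Lambda-E)\be\|\le C\nu/\eta$, so it has exactly two. Hence, if there are
fewer than two, both terms on the left of \eqref{eq:claim} vanish.

Suppose then that $\lambda_j\ge\lambda_k$ are two eigenvalues in $J'$. Write
\eqref{eq:psi} as $\psi_j=\be\xi_j+r_j$, where
$\xi_j=(\|g_x\|\psi_j(x),\|g_y\|\psi_j(y))$ and $\|r_j\|\le\eta^5$, and likewise
for $k$. By \eqref{eq:D} the matrix $\Xi$ with columns $\xi_j,\xi_k$ is within
$O(\eta^5)$ of an orthogonal matrix. Now $(H_\Lambda-E)\be$ has range in
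$\ell^2(B)$, while $r_j$ vanishes on $B$. Therefore
\[
 h\xi_j=\be^*(H_\Lambda-E)\psi_j=(\lambda_j-E)\,\be^*\psi_j
 =(\lambda_j-E)\,\xi_j+O(\nu\eta^3),
\]
and so $h=\Xi\diag(\lambda_j-E,\lambda_k-E)\,\Xi^T+O(\nu\eta^3)$. We read off
\begin{align*}
 (E+h_+,E+h_-)&=(\lambda_j,\lambda_k)+O(\nu\eta^3),&
 |\tau|&=\Omega\,|\xi_j(2)\xi_k(2)|+O(\nu\eta^3),\\
 \|g_x\|^2\|g_y\|^2W_{jk}(x,y)&=(\det\Xi)^2=1+O(\eta^5),&
 X_{jk}&=D\,\xi_j(2)\xi_k(2)+O(L\eta^5).
\end{align*}
If one of the two terms on the left of \eqref{eq:claim} is nonzero, then
$\|h\|\le3\nu$ and $\Omega\ge\eta\nu/4$. As $f$ has Lipschitz constant
$C/(\eta\nu)$, the claim follows.

\emph{Step 4: averaging over $\omega_x,\omega_y$.} We have
$\drm\omega_x\drm\omega_y=\|g_x\|^2\|g_y\|^2\drm\varepsilon_x\drm\varepsilon_y$,
which produces exactly the factor in \eqref{eq:claim}. On $\{\|h\|\le3\nu\}$ we
have $|\omega_v-\Sigma(v,v)|\le C\nu/\eta^2$ for $v=x,y$. By (c) we may thus
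replace $\rho(\omega_v)$ by $w_v=\rho(\Sigma(v,v))$, with an error
$O(\nu/\eta^2)$. The functions $f$ and $f_\nu$ agree at $(E+h_+,E+h_-)$ unless
$\|h\|\le3\nu$ and one of $|h_+|$, $|h_-|$, $|\Omega-\nu|$ is $O(\eta\nu)$. This
exceptional set of $(\varepsilon_x,\varepsilon_y)$ has measure
$O(\nu^2\sqrt\eta)$.

For fixed $\varepsilon=\varepsilon_x-\varepsilon_y$, the condition
$h_-\le0<h_+$ confines $(\varepsilon_x+\varepsilon_y)/2$ to an interval of
length $\Omega$. Hence
\[
 \iint f_\nu(E+h_+,E+h_-)\frac{\tau^2}{\Omega^2}\,
 \drm\varepsilon_x\drm\varepsilon_y
 =\int_{\{\Omega\le\nu\}}\frac{\tau^2}\nu\,\drm\varepsilon
 =2\nu^2\,\Phi(\tau/\nu).
\]
We conclude that for distant pairs, on $\cA$,
\begin{equation}\label{eq:pair}
 \EE_{\{x,y\}}Z_{xy}=2\nu^2\,w_xw_y\,D^2\,\Phi(\tau/\nu)+O(\nu^2L^2\sqrt\eta).
\end{equation}

\emph{Step 5: summation.} We insert \eqref{eq:pair} into \eqref{eq:Z} and
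estimate $D^2$ by \eqref{eq:D}. The error terms in \eqref{eq:pair} add up to
$o(\nu^2)$. So do the pairs with $|x-y|>R$, because the bound \eqref{eq:pbound}
holds in $\Lambda$ as well. The remaining pairs with
$\dist(x,\Lambda^c)\le2R$ contribute $O(\nu^2R^{d+3}/L)$.

For all other distant pairs, \eqref{eq:local} shows that $\Sigma$, $\|g_x\|$ and
$\|g_y\|$ differ from their counterparts on $\ZZ^d$ by at most $\e^{-cR}$,
outside an event of probability $\e^{-cR}$. By (c), the H\"older continuity of
$\Phi$ and stationarity,
\[
 \EE\{w_xw_y\Phi(\tau/\nu)\one_\cA\}=p_{y-x}(\nu)+O(\eta^c).
\]
The terms with $|y|\le\sqrt\ell$ or $|y|>R$ in the sums of the proposition are
$O(\ell^{d/2+1})$ in total. Together with Step 2 and Lemma \ref{lem:volume},
this shows that $\Psi(f)/\nu^2$ lies between the two bounds of the proposition.

Taking $f=f^\pm$ we obtain the proposition with $\bar\sigma(\nu)$ replaced by
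$\sigma_*(\nu)=\pi\Psi(f_\nu\one_{\{\lambda-\lambda'>\eta\nu\}})$. In particular
$\sigma_*(\nu)\le C\nu^2\ell^{d+2}$ by \eqref{eq:pbound}. Let $\nu_0=\nu$ and
$\nu_{k+1}=\eta(\nu_k)\nu_k$. Decomposing $T_\nu$ into strips gives
$\nu\bar\sigma(\nu)=\sum_{k\ge0}\nu_k\sigma_*(\nu_k)$, and the terms with
$k\ge1$ sum to $o(\nu^3)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Put $S(\ell)=\e^{2\ell}\bar\sigma(\e^{-\ell})$. This function is locally
bounded, by Proposition \ref{prop:two} and the finiteness of $M$. Consider
\[
 \theta_N(y)=\int_1^Np_y(\e^{-\ell})\,\drm\ell
 =\EE\Bigl\{w_0w_y\int_{\e t_y}^{\e^Nt_y}\Phi(\tau)\frac{\drm\tau}\tau\Bigr\}
 \le\frac{\|\rho\|_\infty^2}{12}.
\]
Let $N\to\infty$ and $y/N\to x\ne0$. By Lemma \ref{lem:t}, $\theta_N(y)$ tends
to $n(E)^2/12$ if $\gamma(x)<1$, and to $0$ if $\gamma(x)>1$. By
\eqref{eq:pbound} the sites with $|y|>CN$ are negligible if $C$ is large. We
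integrate Proposition \ref{prop:two} over $\ell$, use $\sqrt\ell\le\sqrt N$, and
obtain by dominated convergence
\[
 \lim_{N\to\infty}\frac1{N^{d+2}}\int_1^NS(\ell)\,\drm\ell
 =\frac{\pi\,n(E)^2}{12}\int_{\{\gamma(x)\le1\}}x_1^2\,\drm x=\frac\kappa{d+2}.
\]
Integration by parts turns this into
$N^{-1}\int_1^NS(\ell)\ell^{-d-1}\drm\ell\to\kappa$.
\end{proof}

\section{Lower bound at every frequency}\label{sec:lower}

In this section we prove Theorem \ref{thm:lower}. By Lemma \ref{lem:t}, $t_y$
decreases from far above $\nu$ to far below $\nu$ along about $\ell^{d-1}$
parallel lines. We must show that on each line it has a fair chance to be
comparable to $\nu$ at a site where $w_y$ is positive. The first lemma rules out
jumps, and the second one deals with $w_y$.

\begin{lemma}\label{lem:iso}
There is a universal constant $K$ with the following property. Let $B$ be
finite, let $P_1,P_2\ne0$ be multi-affine, and put
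$\zeta=\log\|P_1\|-\log\|P_2\|$. Then for all $r\in\RR$
\[
 \min\{\PP_B(\zeta>r),\,\PP_B(\zeta\le r)\}\le C\,\PP_B(|\zeta-r|\le K).
\]
\end{lemma}

\begin{proof}
Consider first one variable. The sets $\{\zeta>r\}$ and $\{\zeta\le r\}$ in
$[-a,a]$ are defined by a quadratic inequality, so each has at most two
components. Let $m$ be the smaller of their Lebesgue measures, and assume $m>0$.
Each set contains an interval of length $m/2$. Sliding one of these intervals
into the other, we find an interval $J_0$ of length $m/2$ in which both sets
have density $1/2$. By Lemma \ref{lem:poly}, $\zeta$ is within $K/2$ of some
constant on nine tenths of $J_0$, where $K$ is universal. This part of $J_0$
meets both sets, so $|\zeta-r|\le K$ on it. Since $\rho$ is bounded above and
below on $[-a,a]$, the claim follows.

In general, the Efron--Stein inequality and the case of one variable give
\[
 \Var_B\one_{\{\zeta>r\}}\le\sum_{x\in B}\EE_B\Var_{\{x\}}\one_{\{\zeta>r\}}
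 \le C|B|\,\PP_B(|\zeta-r|\le K).
\]
The left side is at least half of the minimum in the statement.
\end{proof}

Let $B(y)$ and $B^-(y)$ be the cubes with centre $y$ and radii $b$ and $b-1$.

\begin{lemma}\label{lem:sweep}
Under the assumptions of Theorem \ref{thm:lower} there are $\delta\in(0,1)$,
$b\ge2$ and $c_0>0$ such that, for every $\Gamma\supset B(y)$, almost surely
\[
 \PP_{B(y)}\bigl(|\Sigma_z|\le a-\delta\text{ for some }z\in B^-(y)\bigr)\ge c_0 .
\]
In particular $n(E)>0$.
\end{lemma}

\begin{proof}
Choose $\delta$ such that $a_1=a-\|U\|-2\delta$ is positive and $|E|<2d+a_1$.
Write $B=B(y)$ and $B^-=B^-(y)$. The compression of $F$ to $B^-$ is $H_{B^-}-E$.
So the numbers of negative eigenvalues of these two matrices differ by at most
$|B\setminus B^-|=O(b^{d-1})$.

If all $\omega_z$, $z\in B^-$, lie in $I_-=[-a+\delta,-a+2\delta]$, then
$H_{B^-}\le-\Delta_{B^-}-a_1$. If they all lie in $I_+=[a-2\delta,a-\delta]$,
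then $H_{B^-}\ge-\Delta_{B^-}+a_1$. The interval $(E-a_1,E+a_1)$ meets
$(-2d,2d)$, so for large $b$ it contains at least $cb^d$ eigenvalues of
$-\Delta_{B^-}$. Hence we can fix $b$ such that $F$ has more negative
eigenvalues in the first case than in the second.

For $z\in B^-$ choose independent uniform variables $\omega_z^\pm\in I_\pm$, and
raise the values from $\omega_z^-$ to $\omega_z^+$ one site at a time, in a
fixed order. At some site $z$ the determinant of $F$ vanishes on the way. Almost
surely this means that $\Sigma_z\in[\omega_z^-,\omega_z^+]$ in the current
configuration. Each of the $|B^-|$ intermediate configurations has a law with
bounded density relative to $\PP_B$, which proves the inequality. For
$\Gamma=\ZZ^d$, stationarity gives $\PP(|\Sigma_0|\le a-\delta)\ge c_0/|B^-|$,
and so $n(E)>0$ by Lemma \ref{lem:t}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
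We have $\kappa>0$ by Lemma \ref{lem:sweep}. Choose $c_1,C_1>0$ such that
$\gamma(y)\le\ell/2$ for $|y|\le c_1\ell$ and $\gamma(y)\ge2\ell$ for
$|y|\ge C_1\ell$. Let
\[
 \mathcal Y=\{y\in\ZZ^d:\lfloor c_1\ell\rfloor\le y_1\le\lceil C_1\ell\rceil,\
 |y_i|\le c_1\ell\text{ for }i\ge2\}.
\]

\emph{Step 1: the origin.} Let $\tilde g$ and $\tilde\Sigma$ be the objects
$g_0$ and $\Sigma_0$ for $B=\{0\}$ and $\Gamma=\{x:|x|\le c_1\ell/2\}$. Put
\[
 \cW=\{|\tilde\Sigma|\le a-\delta/2,\ \|\tilde g\|\le K_0\}.
\]
By Lemma \ref{lem:sweep} and \eqref{eq:local} we can fix $K_0$ such that
$\PP(\cW)\ge c$ for all small $\nu$. The event $\cW$ does not depend on the
$\omega_x$ near $\mathcal Y$. Let $z$ be within distance $b$ of $\mathcal Y$.
Again by \eqref{eq:local}, on $\cW$ and outside an event of probability
$\e^{-c\ell}$, the quantities \eqref{eq:t} of the pair $\{0,z\}$ satisfy
\begin{equation}\label{eq:origin}
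 w_0\ge\min_{[-a,a]}\rho,\qquad 1\le\|g_0\|\le K_0+1 .
\end{equation}

\emph{Step 2: a coarse amplitude.} Let $\hat G=G_{\ZZ^d\setminus\{0\}}$, and let
$\hat b$ be the indicator function of the neighbours of $0$. For the pair
$\{0,z\}$ we have $\hat G\delta_z=\hat G(z,z)g_z$ and
$\Sigma(0,z)=\langle\hat b,g_z\rangle$. Therefore
\[
 \zeta(z):=\log|\langle\hat b,\hat G\delta_z\rangle|-\log\|\hat G\delta_z\|
 =\log(t_z\|g_0\|),
\]
which is almost surely finite. Put $A(y)=\EE_{B(y)}\zeta(y)$. By Lemma
\ref{lem:rational} and \eqref{eq:harnack}, the difference $\zeta(z)-A(y)$ is
$B(y)$-tame for every $z\in B^-(y)$. Together with Lemma \ref{lem:t} this gives
$A(y)=-\gamma(y)+o(\ell)$ in probability, uniformly in $y\in\mathcal Y$.

\emph{Step 3: crossing a level.} We claim that there is a constant $K_1$ such
that for all $r\in\RR$ and all neighbours $y,y'\in\mathcal Y$, with
$B'=B(y)\cup B(y')$,
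\begin{equation}\label{eq:cross}
 |\PP_{B'}(A(y)>r)-\PP_{B'}(A(y')>r)|\le C\Pi,
\end{equation}
where $\Pi=\PP_{B'}(|A(y)-r|\le K_1)+\PP_{B'}(|A(y')-r|\le K_1)$.

Indeed, $\zeta(y)=\log\|P_1\|-\log\|P_2\|$ with $P_1,P_2$ multi-affine in
$\omega_{B'}$. By Lemma \ref{lem:poly}, $A(y)$ differs by a bounded amount from
\[
 \tfrac12\log\EE_{B(y)}\|P_1\|^2-\tfrac12\log\EE_{B(y)}\|P_2\|^2 .
\]
This expression has the form considered in Lemma \ref{lem:iso}, in the variables
indexed by $B'\setminus B(y)$ and with $L^2$-valued functions. So for large
$K_1$ the probability $\PP_{B'}(A(y)>r)$ is within $C\Pi$ of $0$ or of $1$. The
same holds for $y'$.

Hence \eqref{eq:cross} can fail only if $\Pi$ is small, one of the two
probabilities is close to $1$, and the other is close to $0$. In that case
$|A(y)-A(y')|>2K_1$ with $\PP_{B'}$-probability at least $1/2$. But
$A(y)-A(y')$ is $B'$-tame, by Lemma \ref{lem:rational}, \eqref{eq:harnack} and
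Jensen's inequality. For large $K_1$ this is a contradiction.

Now take $r=-\ell-K_2$, with a constant $K_2$ to be chosen below. Multiply
\eqref{eq:cross} by $\one_\cW$, take expectations, and sum along a line of
$\mathcal Y$ in the first coordinate direction. By Step 2,
$\PP(\cW,A(y)>r)$ equals $\PP(\cW)-o(1)$ at the first site of the line and
$o(1)$ at the last one. There are at least $c\ell^{d-1}$ lines, so
\begin{equation}\label{eq:count}
 \sum_{y\in\mathcal Y}\PP\bigl(\cW,\ |A(y)-r|\le K_1\bigr)\ge c\,\ell^{d-1}.
\end{equation}

\emph{Step 4: conclusion.} The event in \eqref{eq:count} does not depend on
$\omega_{B(y)}$. Choose $K_3$ such that $|\zeta(z)-A(y)|\le K_3$ for all
$z\in B^-(y)$ with $\PP_{B(y)}$-probability at least $1-c_0/2$. Apply
Lemma \ref{lem:sweep} with $\Gamma=\ZZ^d\setminus\{0\}$, and note that
$\Sigma_z$ for this $\Gamma$ is the entry $\Sigma(z,z)$ of the pair $\{0,z\}$.
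With $\PP_{B(y)}$-probability at least $c_0/2$ there is thus a site
$z\in B^-(y)$ with $w_z\ge\min_{[-a,a]}\rho$ and $|\zeta(z)-A(y)|\le K_3$.

Set $K_2=K_1+K_3+\log4$. If also $|A(y)-r|\le K_1$ and \eqref{eq:origin} holds,
then $c\nu\le t_z\le\nu/4$, and so $w_0w_z\Phi(t_z/\nu)\ge c$. Therefore
\[
 \sum_{z\in B^-(y)}p_z(\nu)\ge
 c\,\PP\bigl(\cW,\ |A(y)-r|\le K_1\bigr)-C\e^{-c\ell}.
\]
Each $z$ belongs to boundedly many cubes $B^-(y)$. Summing over
$y\in\mathcal Y$ and using \eqref{eq:count} gives
$\sum_{z_1\ge c_1\ell/2}p_z(\nu)\ge c\,\ell^{d-1}$. By Proposition
\ref{prop:two}, $\bar\sigma(\nu)\ge\nu^2(c\,\ell^{d+1}-C\ell^{d/2+1})$.
\end{proof}

\section{The model on $\ZZ$}\label{sec:1d}

Let $d=1$ and $u=0$. Let $\phi$ solve $H\phi=E\phi$ with $\phi(0)=0$ and
$\phi(1)=1$. Put $\bv_y=(\phi(y),\phi(y-1))$ and
$\cF_y=\sigma(\omega_x:x<y)$. Then $\bv_y$ is $\cF_y$-measurable, and
$\bv_{y+1}=T_y\bv_y$ with bounded i.i.d.\ transfer matrices
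$T_y\in\mathrm{SL}_2(\RR)$. Their law is strongly irreducible and proximal, so
$\gamma_E>0$ and there is a unique stationary measure $\chi$ on the projective
line \cite{BL}. We use two classical theorems for such products.
\begin{enumerate}[(A)]
\item \emph{Large deviations} \cite{LeP,BL}. For each $\epsilon>0$ there are
$c,C$ such that for all unit vectors $\bv$ and all $k$
\[
 \PP\bigl(\bigl|\log\|T_k\cdots T_1\bv\|-k\gamma_E\bigr|>\epsilon k\bigr)
 \le C\e^{-ck}.
\]
\item \emph{Renewal theorem} \cite{Kes,GL}. If $\varphi$ is even, continuous and
compactly supported in $\RR^2\setminus\{0\}$, then for each unit vector $\bv$
\[
 \lim_{r\downarrow0}\sum_{k\ge1}\EE\,\varphi(r\,T_k\cdots T_1\bv)
 =\frac1{\gamma_E}\iint\varphi(\e^t\theta)\,\drm t\,\chi(\drm\theta).
\]
\end{enumerate}
Since the matrices are bounded, (A) gives $\beta\in(0,1)$ such that
\begin{equation}\label{eq:neg}
 \EE\bigl\{\|\bv_{y+k}\|^{-\beta}\mid\cF_y\bigr\}\le C\e^{-ck}\|\bv_y\|^{-\beta}.
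\end{equation}
Stopping at the first $y\geq y_0$ with $\|\bv_y\|>A$, we deduce for all $A>0$
and $y_0\ge1$
\begin{equation}\label{eq:visits}
 \sum_{y\ge y_0}\EE\bigl\{(A/\|\bv_y\|)^\beta\one_{\{\|\bv_y\|>A\}}
 \mid\cF_{y_0}\bigr\}\le C .
\end{equation}
So the expected number of visits to any annulus $\{A<\|\bv\|\le2A\}$ is bounded,
and this holds for any initial vector. Consequently (B) extends to even
continuous $\varphi$ with $|\varphi(\bv)|\le C\min\{\|\bv\|^c,\|\bv\|^{-c}\}$.
Moreover, the limit in (B) is uniform in $\bv$. Indeed, $T_3T_2T_1$ has an
absolutely continuous law on $\mathrm{SL}_2(\RR)$, so the law of
$T_3T_2T_1\bv$ depends continuously on $\bv$ in total variation. This makes the
sums over $k\ge3$ equicontinuous in $\bv$.

For $y\ge2$ the function $g_y$ of the pair $\{0,y\}$ vanishes on $(-\infty,0]$
and equals $\phi/\phi(y)$ on $[1,y]$. Hence $\Sigma(0,y)=1/\phi(y)$, and
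\begin{equation}\label{eq:t1d}
 t_y=\frac1{\|g_0\|\,S_y},\qquad
 S_y^2=\sum_{z=1}^y\phi(z)^2+\phi(y)^2\,\|G_{(y,\infty)}\delta_{y+1}\|^2 .
\end{equation}
Furthermore
$\Sigma(y,y)=E+\phi(y-1)/\phi(y)+G_{(y,\infty)}(y+1,y+1)$. Since
$\|\bv_y\|\le S_y\le\|\bv_y\|\|g_y\|$, the variable $\log t_y+\log\|\bv_y\|$ is
tame. With (A) it follows that for every $\epsilon>0$
\begin{equation}\label{eq:window}
 \sum_{y>0:\ |y-\ell/\gamma_E|>\epsilon\ell}y^2\,p_y(\nu)\le C\e^{-c\ell}.
\end{equation}
Here we use $p_y\le C\,\PP(t_y\le\nu)$ for small $y$, and
$p_y\le C\,\EE\min\{1,t_y^2/\nu^2\}$ for large $y$.

\begin{lemma}\label{lem:renewal}
We have $\sum_{y>0}p_y(\nu)\to n(E)^2/(12\gamma_E)$ as $\nu\downarrow0$.
\end{lemma}

\begin{proof}
Let $y_0=\lfloor c_2\ell\rfloor$, with $c_2\in(0,1/(2\gamma_E))$ so small that
always $\sum_{z=1}^{y_0}\phi(z)^2\le\nu^{-1/2}$. Let $\tilde g$ and
$\tilde\Sigma$ be the objects $g_0$ and $\Sigma_0$ for $B=\{0\}$ and
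$\Gamma=\{x:|x|<y_0/2\}$. They are $\cF_{y_0}$-measurable. Put
$A=1/(\nu\|\tilde g\|)$. Then $A\le1/\nu$, and $A\ge\nu^{-1/2}$ with probability
at least $1-C\nu^{s/2}$.

Fix an integer $m\ge1$. In each term $p_y(\nu)$ with $y>y_0$ we may replace
$w_0$ by $\rho(\tilde\Sigma)$ and $\|g_0\|$ by $\|\tilde g\|$, with an error
$O(\e^{-c\ell})$. This follows from \eqref{eq:local} and
Lemma \ref{lem:green}(ii). By \eqref{eq:neg} the terms with $y>C\ell$ are
negligible both before and after the replacement, and by \eqref{eq:window} so
are the original terms with $y\le y_0+m$. Thus
\[
 \sum_{y>0}p_y(\nu)=\EE\bigl\{\rho(\tilde\Sigma)\,\one_{\{A\ge\nu^{-1/2}\}}\,
 \mathcal S\bigr\}+o(1),\qquad
 \mathcal S=\sum_{y>y_0+m}\EE\bigl\{w_y\Phi(A/S_y)\mid\cF_{y_0}\bigr\}.
\]
We have $\EE\rho(\tilde\Sigma)\to n(E)$. It remains to show that $\mathcal S$ is
close to $n(E)/(12\gamma_E)$, uniformly on $\{A\ge\nu^{-1/2}\}$, if $m$ is large
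and then $\nu$ is small.

Let $S_{y,m}$ be defined like $S_y$, with the sum in \eqref{eq:t1d} restricted
to $y-m\le z\le y$. Then $S_{y,m}\ge\|\bv_y\|$. For $\epsilon\in(0,1)$ let
$\Phi^+(\tau)$ and $\Phi^-(\tau)$ be the maximum and the minimum of $\Phi$ on
$[\tau/(1+\epsilon),\tau]$. If $S_y^2-S_{y,m}^2\le\epsilon^2A^2$, then
\begin{equation}\label{eq:sandwich}
 \Phi^-(A/S_{y,m})\le\Phi(A/S_y)\le\Phi^+(A/S_{y,m}).
\end{equation}
Otherwise, for small $\nu$, there is $k>m$ with $y-k>y_0$ and
$\|\bv_{y-k}\|>\epsilon A/(2k)$. All three terms in \eqref{eq:sandwich} are
bounded by $C(A/\|\bv_y\|)^\beta$. By \eqref{eq:neg} and \eqref{eq:visits}, the
total contribution of this second case is at most
\begin{equation}\label{eq:tail}
 C\sum_{k>m}\e^{-ck}\sum_{z>y_0}\EE\bigl\{(A/\|\bv_z\|)^\beta
 \one_{\{\|\bv_z\|>\epsilon A/(2k)\}}\mid\cF_{y_0}\bigr\}
 \le C\sum_{k>m}\e^{-ck}(k/\epsilon)^\beta .
\end{equation}

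Next, $w_y$ and $S_{y,m}$ are functions of $\bv_{y-m}$ and of $\omega_x$,
$x\ge y-m$. They are homogeneous in $\bv_{y-m}$ of degrees $0$ and $1$.
Therefore
\[
 \EE\bigl\{w_y\Phi^\pm(A/S_{y,m})\mid\cF_{y-m}\bigr\}=\varphi^\pm(\bv_{y-m}/A)
\]
with even functions $\varphi^\pm$ which do not depend on $y$ or $\nu$. They are
continuous by bounded convergence, since for each initial vector we have
$\phi(y)\ne0$ and $\Sigma(y,y)\ne\pm a$ almost surely. By (FM) they are bounded
by $C_m\min\{\|\bv\|^s,\|\bv\|^{-2}\}$.

As $\|\bv_{y_0}\|/A\le\nu^{1/4}$, we may apply (B). The integral of $\Phi^\pm$
over $t$ does not depend on the value of $S_{y,m}$. Under $\chi$, the ratio
$\phi(y-1)/\phi(y)$ has the law of $G_{(-\infty,y)}(y-1,y-1)$, because the
latter is a stationary solution of the same recursion. So the mean of $w_y$
under $\chi$ is $\EE\rho(\Sigma_0)=n(E)$. We obtain, uniformly on
$\{A\ge\nu^{-1/2}\}$,
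\[
 \sum_{y>y_0+m}\EE\bigl\{w_y\Phi^\pm(A/S_{y,m})\mid\cF_{y_0}\bigr\}
 \longrightarrow\frac{n(E)}{\gamma_E}\int_0^\infty\Phi^\pm(\tau)\frac{\drm\tau}\tau .
\]
Now let $m\to\infty$, so that \eqref{eq:tail} tends to zero, and then let
$\epsilon\to0$. Both integrals tend to $1/12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1d}]
By reflection symmetry $p_{-y}=p_y$. Proposition \ref{prop:two},
\eqref{eq:window} and Lemma \ref{lem:renewal} give
\[
 \frac{\bar\sigma(\nu)}{\pi\nu^2}
 =2\Bigl(\frac\ell{\gamma_E}\Bigr)^2\frac{n(E)^2}{12\gamma_E}+o(\ell^2),
\]
and $n(E)>0$ by Lemma \ref{lem:sweep}.
\end{proof}

\appendix
\section{Reduction to finite volume}\label{sec:app}

Here we prove Lemma \ref{lem:volume}. A reduction of this kind is also the first
step in \cite{KLM}. Let $f$ be admissible. For finite $\Gamma$ put
\[
 k_\Gamma(x,y)=\EE\sum_{j,k}f(\lambda_j,\lambda_k)\,
 \psi_j(x)\psi_j(y)\psi_k(x)\psi_k(y),
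\]
where $\lambda_j,\psi_j$ now refer to $H_\Gamma$. Only terms with $j\ne k$
occur. Thus \eqref{eq:minami} gives
\begin{equation}\label{eq:k1}
 |k_\Gamma(x,y)|\le C\nu^2|\Gamma|^2,
\end{equation}
and orthogonality gives, for every cube $\Lambda$,
\begin{equation}\label{eq:k2}
 \Psi_\Lambda(f)=-\frac1{2|\Lambda|}\sum_{x,y\in\Lambda}(x_1-y_1)^2k_\Lambda(x,y).
\end{equation}

We apply the Helffer--Sj\"ostrand formula in each of the two variables. It
provides a function $\tilde f$ on $\CC^2$, supported where $\re z,\re z'\in J$
and $|\im z|,|\im z'|\le1$, such that $|\tilde f|\le\nu^{-C}|\im z\,\im z'|^3$
and
\[
 k_\Gamma(x,y)=\int\tilde f(z,z')\,
 \EE\{G_\Gamma(z;x,y)G_\Gamma(z';x,y)\}\,\drm^2z\,\drm^2z' .
\]
For small $\nu$ we have $J\subset I$. We use $|G_\Gamma(z;x,y)|\le|\im z|^{-1}$
and its consequence $\EE|G_\Gamma(z;x,y)|\le C|\im z|^{s-1}\e^{-\mu|x-y|}$. They
imply
\[
 |k_\Lambda(x,y)|\le\nu^{-C}\e^{-\mu|x-y|}.
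\]
Let $\Lambda_x=\{v\in\Lambda:|v-x|\le2R\}$. For $|x-y|\le R$ the resolvent
identity gives
$\EE|G_\Lambda(z;x,y)-G_{\Lambda_x}(z;x,y)|\le C|\im z|^{-2}\e^{-cR}$, and hence
\[
 |k_\Lambda(x,y)-k_{\Lambda_x}(x,y)|\le\nu^{-C}\e^{-cR}.
\]

Since $R\ge\ell^2$, we may therefore restrict \eqref{eq:k2} to $|x-y|\le R$ and
replace $k_\Lambda$ by $k_{\Lambda_x}$, with an error $O(\nu^3)$. Let $\Lambda$
have side $L'\ge L$. For all but a fraction $CR/L'$ of the sites $x$, the set
$\Lambda_x$ is a translate of $\Lambda^*=[-2R,2R]^d\cap\ZZ^d$. For the remaining
sites we use \eqref{eq:k1}. By stationarity,
\[
 \Psi_\Lambda(f)=-\frac12\sum_{|y|\le R}y_1^2\,k_{\Lambda^*}(0,y)
 +O\bigl(\nu^2R^{3d+3}/L'\bigr)+O(\nu^3).
\]
As $L'\to\infty$ the left side tends to $\Psi(f)$. Comparing this limit with the
case $L'=L=R^{3d+3}$ proves the lemma. \qed

\end{document}
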